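\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\trop}{^{\mathrm t}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
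\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title[A converse to the balancing condition]{A converse to the balancing condition\\ for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
T.\ Y.\ Yu showed that tropicalized curves in the skeleton of a semi-stable degeneration are balanced.
We prove a converse for maximal Kulikov degenerations of Calabi--Yau threefolds.
Curves in general position satisfy a positive form of the balancing condition.
We show that every tropical curve satisfying it strictly has a multiple which is the tropicalization of an infinitesimally rigid algebraic curve.
Hence every positively balanced tropical curve, of any genus and valence, is a limit of normalized tropicalizations.
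The curves are assembled over a finite field and then lifted.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

Tropical curves are useful in algebraic geometry to the extent that they come from algebraic curves.
Most of what is known about this concerns toric varieties.
There, lifting theorems exist for plane curves \cite{Mik}, in genus zero \cite{NS}, in genus one \cite{Sp,RSW}, and for non-superabundant curves \cite{CFPU}.

Mirror symmetry \cite{KS,GS} calls for tropical curves on a compact base, the skeleton of a degenerating Calabi--Yau variety.
Yu \cite{Yu} found the balancing condition in such a global setting, and we begin by recalling it.

Let $\kappa$ be an algebraically closed field of characteristic zero, $k=\kappa(\!(t)\!)$ and $k^\circ=\kappa[\![t]\!]$.
Let $\fX$ be a regular flat projective $k^\circ$-scheme with generic fiber $X$.
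Suppose that its special fiber $X_0=\sum_{i\in I}D_i$ is a reduced simple normal crossing divisor, and that all nonempty intersections of components are irreducible.
The dual complex $S_\fX\subset\R^I$ has the basis vectors $\spn{D_i}$ as vertices, and it is a retract of $X^{\mathrm{an}}$ \cite{Ber}.
A projective curve $C$ mapping to $X$, possibly over a finite extension of $k$, retracts onto a weighted graph $C\trop\subset S_\fX$.
If $C$ is singular or reducible we use its normalization, and weights of overlapping edges are added.

Consider first a tropical curve $\Gamma$ in the $1$-skeleton of $S_\fX$, that is, a weight $w_e\in\Q_{\ge0}$ on each edge $e$.
The sum of weights at a vertex $v\in I$ is
\[\sigma_v=\sum_{e=\{v,v'\}}w_e\big(\spn{D_{v'}}-\spn{D_v}\big)\in\Q^I.\]
Put $L_i=\cO(D_i)|_{D_v}$, and define $\alpha_v\colon N_1(D_v)_\R\to\R^I$ by $\alpha_v(\beta)=(\beta\cdot L_i)_{i}$.
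Yu's condition is that $\sigma_v$ lies in the image of $\alpha_v$.
Equivalently, $a\cdot\sigma_v=0$ for every $a\in\R^I$ such that $\sum a_iL_i$ is numerically trivial.

\bigskip
\paragraph{\textbf{Question}} Which balanced tropical curves in $S_\fX$ come from curves in $X$?
\bigskip

Some positivity has to be added, since $\sigma_v$ must be the image of an effective class.
For curves in general position the class is moreover movable, which leads to the following definition.

\begin{defin}
We say that $\Gamma$ is \emph{positively balanced} if, for every vertex $v$, we have $a\cdot\sigma_v\ge0$ whenever $\sum a_iL_i$ is pseudo-effective on $D_v$.
It is \emph{strictly} positively balanced if in addition equality holds only when $\sum a_iL_i$ is numerically trivial.
\end{defin}

Let $\Mov(D_v)$ be the cone of movable curve classes, the dual of the pseudo-effective cone.
By convex duality, the two conditions say respectively that $\sigma_v$ lies in the closure of $\alpha_v(\Mov(D_v))$, and that $\sigma_v=\alpha_v(\beta_v)$ for a rational class $\beta_v$ in the interior of $\Mov(D_v)$.

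We call $\fX$ a \emph{maximal Kulikov degeneration of Calabi--Yau threefolds} if $X$ is a geometrically connected threefold with $H^1(X,\cO_X)=0$, the sheaf $\omega_{\fX/k^\circ}$ is trivial, and every $D_v$ contains a zero-dimensional stratum.\footnote{The last condition holds as soon as $\dim S_\fX=3$, because $S_\fX$ is then a pseudo-manifold \cite{NX}.}
Our main result is that for such degenerations the conditions at the vertices suffice.

\begin{thm}\label{thm:main}
Let $\fX$ be a maximal Kulikov degeneration of Calabi--Yau threefolds, and let $\Gamma$ be strictly positively balanced.
Then there exist an integer $m\ge1$, a projective nodal curve $C$ over $k$, and an unramified morphism $C\to X$ with normal bundle $N_C$, such that
\[C\trop=m\Gamma\qquad\text{and}\qquad H^0(C,N_C)=0.\]
Moreover, choose rational classes $\beta_v$ in the interior of $\Mov(D_v)$ with $\alpha_v(\beta_v)=\sigma_v$, and a nowhere dense closed subset $Z\subset X_0$.
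Then we can arrange that the reduction of $C$ has no component in $Z$, and that its part in $D_v$ has class $m\beta_v$.
\end{thm}

Nothing is lost by working in the $1$-skeleton.
Any graph with rational vertices in $S_\fX$ lies in the $1$-skeleton of a projective subdivision which is unimodular after a finite base change \cite{KKMS}.
The corresponding model is again a maximal Kulikov degeneration, with the same retraction.
We call a tropical curve with rational vertices and weights positively balanced if it is so on some such model.

\begin{cor}\label{cor:main}
Let $\fX$ be a maximal Kulikov degeneration of Calabi--Yau threefolds.
\begin{enumerate}[(1)]
\item Every positively balanced tropical curve $\Gamma\subset S_\fX$ is a limit of normalized tropicalizations. More precisely, there is a tropical curve $\Gamma'$ such that, for every rational $\eta>0$, a multiple of $\Gamma+\eta\Gamma'$ is the tropicalization of an infinitesimally rigid curve.
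\item Conversely, let $\Gamma$ lie in the $1$-skeleton. Suppose there is a constant $c$ such that, for every nowhere dense closed $Z\subset X_0$, some multiple $m\Gamma$ is the tropicalization of a curve of degree at most $cm$ whose reduction has no component in $Z$. Then $\Gamma$ is positively balanced.
\end{enumerate}
\end{cor}

So on each model, the weights realized by curves in general position, in the sense of (2), lie in the cone of positively balanced weights, and they include every rational point of its relative interior.

\begin{eg}
Let $v$ be a vertex of a subdivision lying outside the $1$-skeleton of the original complex.
Thus $v$ lies in the smooth locus of the non-archimedean SYZ fibration \cite{NXY}.
Then $D_v$ is a toric variety with its toric boundary, so every pseudo-effective class is a nonnegative combination of boundary divisors.
Since the weights are nonnegative, positive balancing at $v$ is just Yu's condition.
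\end{eg}

\begin{eg}
Take the quintic pencil $x_0x_1x_2x_3x_4+tF_5=0$ with $F_5$ general, and blow up the components of the special fiber one after another.
This gives a maximal Kulikov degeneration whose skeleton is the boundary of a $4$-simplex.
Our results apply to it and to all the subdivided models.
See \cite{MPS,Ya} for these and other examples.
\end{eg}

For compact Calabi--Yau targets, Nishinou treated lines on the quintic \cite{Ni1} and curves on abelian surfaces \cite{Ni2}.
Hicks \cite{Hi} proved that rigid trivalent curves in tropical abelian threefolds have unobstructed Lagrangian lifts, which gives realizability conditionally on mirror symmetry.
Zahariuc \cite{Za} constructed rigid stable maps of every genus to very general quintics by a different degeneration.
I know of no earlier general converse to the balancing condition for compact Calabi--Yau threefolds.
Note that we do not control $m$ or the genus, that $C$ may be reducible, and that degenerations without a Kulikov model are not covered.

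As in \cite{NS}, we build a curve in $X_0$ and deform it.
There are two difficulties: the curves in adjacent components must meet the double surface in the same points, and the deformation is usually obstructed.
We overcome both by passing to a large finite field and taking \emph{all} the rational members of suitable families.
Their boundary points are equidistributed, so they can be matched.
They also cross each other very often.
In a Calabi--Yau threefold, turning a crossing into a node removes one obstruction whenever the crossing imposes a new condition on normal vector fields, and we show that there are enough such crossings.

Reduction modulo $p$ goes back to Mori, and killing obstructions by attaching curves is familiar from \cite{GHS}.
Other borrowed ideas are credited where they are used.

\bigskip
\paragraph{\textbf{Plan}}
In Section \ref{sec:movable} we represent movable classes by curves on which the tangent bundle is ample.
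Section \ref{sec:embedding} fixes a projective embedding of $X_0$.
In Section \ref{sec:families} we reduce modulo $p$ and construct families with irreducible evaluation fibers.
Section \ref{sec:matching} matches their members along the double surfaces, and Section \ref{sec:rigidity} finds the crossings.
In Section \ref{sec:lifting} we glue, lift, and prove the results above.

\section{Movable classes and the tangent bundle}\label{sec:movable}

In this section $Y$ is one of the components $D_v$, and $D$ is the union of the double surfaces in $Y$.
Thus $K_Y+D\sim0$, and $D$ has a triple point.

We use the following theorem of Campana and P\u{a}un \cite{CP}.
If $(Y,D)$ is a projective simple normal crossing pair with $K_Y+D$ pseudo-effective, then every torsion-free quotient of a tensor power of $\Omega^1_Y(\log D)$ has pseudo-effective first Chern class.

\begin{lem}\label{lem:quotient}
If $Q\ne0$ is a torsion-free quotient of $T_Y$, then $c_1(Q)$ is pseudo-effective and not numerically trivial.
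\end{lem}
\begin{proof}
Let $r$ be the rank of $Q$. We have a nonzero map $(\det Q)^{-1}\to\Omega^r_Y\subset\Omega^r_Y(\log D)$.
As a map to $\Omega^r_Y(\log D)$, it vanishes at a triple point of $D$.
Let $b\colon\widetilde Y\to Y$ be the blow-up of that point, $E$ the exceptional divisor, and $\widetilde D$ the reduced preimage of $D$.
Then $\Omega^1_{\widetilde Y}(\log\widetilde D)=b^*\Omega^1_Y(\log D)$ has trivial determinant, and we get a nonzero map $b^*(\det Q)^{-1}(E)\to\Omega^r_{\widetilde Y}(\log\widetilde D)$.
By the theorem just quoted, $b^*c_1(Q)-E$ is pseudo-effective. Both claims follow.
\end{proof}

We shall also use a consequence of the restriction theorem \cite{MR} and Hartshorne's criterion \cite[6.4.15]{Laz}.
\begin{itemize}
\item[(R)] Let $A$ be ample on a smooth projective threefold, and let $\mathcal E$ be a vector bundle whose nonzero torsion-free quotients all have positive $A$-degree. Then $\mathcal E$ is ample on a general complete intersection curve of a sufficiently divisible multiple of $A$.
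\end{itemize}

\begin{prop}\label{prop:ample}
Every rational class in the interior of $\Mov(Y)$ is a positive rational combination of classes $f_*[C]$, where $C$ is a smooth projective curve and $f\colon C\to Y$ is a morphism with $f^*T_Y$ ample.
\end{prop}

The proof uses the volume estimates of \cite{BDPP,BFJ} and the description of movable classes in \cite{LX}.
Harder--Narasimhan filtrations are approximated on birational models in a similar spirit in \cite{LRT}.

\begin{proof}
By convexity, it suffices to approximate the ray of any interior class $\beta$ by such classes.
Fix an ample $H$ such that all the bundles $(\wedge^rT_Y)(H)$ are globally generated, and fix a norm on $N^1(Y)_\R$.
There is $c>0$ with $G\cdot\beta\ge c\|G\|$ for all pseudo-effective $G$.
So the volume attains a maximum $V_0>0$ on the hyperplane $\{L\mid L\cdot\beta=1\}$, say at $L$.

Let $\eta>0$ be small.
Fujita approximation \cite[11.4.4]{Laz} gives a smooth birational model $\mu\colon Y'\to Y$ and an ample $\Q$-divisor $A$ with $A\le L$ and $A^3\ge V_0-\eta$.
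Here $\le$ is the pseudo-effective order, and we omit pullbacks of classes.

Let $\gamma=P-N$, where $P,N\le c_1H$ are nef classes on $Y'$ or on a higher model.
Siu's inequality \cite[2.2.15]{Laz} gives, for $0\le x\le1$,
\[\vol(A+x\gamma)\ge(A+xP)^3-3x(A+xP)^2N\ge A^3+3xA^2\gamma-c_2x^2,\]
where $c_2$ depends only on $c_1$, $L$ and $H$. Taking $x=\sqrt\eta$ we obtain
\begin{equation}\label{eq:orth}
\vol(L+\sqrt\eta\,\gamma)\le V_0\quad\Longrightarrow\quad A^2\gamma\le(1+c_2)\sqrt\eta.
\end{equation}
Apply this to the elements of a basis of $\beta^\perp\subset N^1(Y)_\R$ and to their negatives.
We find $\mu_*(A^2)=\lambda\beta+O(\sqrt\eta)$, where $\lambda=L\cdot A^2\ge A^3\ge V_0/2$.

Now let $Q'$ be a torsion-free quotient of $\mu^*T_Y$ of rank $r>0$.
Let $Q$ be the torsion-free quotient of $T_Y$ which agrees with it generically, and put $G=c_1(Q)$.
By Lemma \ref{lem:quotient}, $G$ is a nonzero pseudo-effective integral class, so $\|G\|$ is bounded below.
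The image of $\wedge^rT_Y\to\det Q$ is $\mathfrak a\cdot\det Q$, for an ideal $\mathfrak a$ cosupported in codimension at least two.
On a higher model $\mathfrak a$ defines an effective divisor $E$, exceptional over $Y$, and
\[c_1(Q')\cdot A^2=G\cdot A^2-E\cdot A^2.\]
The class $G+H-E$ is nef by the choice of $H$.
Hence $E/\|G\|$ is the difference of the classes
\[\frac{G+H}{\|G\|}+c_3H\qquad\text{and}\qquad\frac{G+H-E}{\|G\|}+c_3H.\]
For a constant $c_3$ independent of $Q'$ and $\eta$, these are nef and bounded by a fixed multiple of $H$.
Adding an effective exceptional divisor to $L$ does not change the volume, so \eqref{eq:orth} applies.
It gives
\[c_1(Q')\cdot A^2\ge\big(\lambda c-O(\sqrt\eta)\big)\|G\|,\]
uniformly in $Q'$. For small $\eta$ this is positive, and (R) concludes the proof.
\end{proof}

\section{Projective geometry of the special fiber}\label{sec:embedding}

Let $U$ be the smooth locus of $X_0$. For an edge $e=\{v,v'\}$ put $D_e=D_v\cap D_{v'}$.
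The equation $\alpha_v(\beta_v)=\sigma_v$ means that $\beta_v\cdot D_e=w_e$ for all $e\ni v$.
The sheaf $\omega_{X_0}$ is trivial.
Since $X_0$ is Du Bois, the cohomology of the structure sheaf commutes with base change \cite{KK}, so $H^1(X_0,\cO)=0$.

Let $H$ be the restriction to $X_0$ of a sufficiently divisible power of an ample line bundle on $\fX$.
Put $V=H^0(X_0,H)$, and let $X_0\subset\PP$ be the resulting embedding.
We may assume the following.
\begin{enumerate}[(H1)]
\item $V$ surjects onto the sections of $H$ on each $D_v$ and on each subscheme of length at most $20$.
\item $H^1(X_0,H^{-1})=H^2(X_0,H^{-1})=0$. (This uses that $X_0$ is Cohen--Macaulay.)
\item $T_{D_v}$ is ample on a general linear section of $D_v$ of codimension two. (This uses Lemma \ref{lem:quotient} and (R).)
\end{enumerate}

Call a curve in $D_v$ \emph{good} if it is smooth, connected, not contained in $Z$, transverse to the double surfaces, and disjoint from the triple curves.
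Call a two-dimensional subspace $\Pi\subset V$ a \emph{good pencil} if its base curve $F_\Pi\subset X_0$ meets every $D_v$ in a good curve.
By (H1) and the usual dimension count, valid in any characteristic, a general pencil through any given point of $U$ is good.
For a good pencil, the Koszul complex, (H2) and $H^1(X_0,\cO)=0$ give
\begin{equation}\label{eq:koszul}
H^0(F_\Pi,H)=V/\Pi,\qquad H^0(F_\Pi,N_{F_\Pi})=\Hom(\Pi,V/\Pi).
\end{equation}

\begin{lem}\label{lem:fields}
A vector field on $\PP$ which is tangent to every $D_v$ is zero.
\end{lem}
\begin{proof}
The subgroup of $\mathrm{PGL}(V)$ preserving each $D_v$ acts faithfully on $X_0$.
We must show that it is finite, that is, that it contains neither $\mathbb G_a$ nor $\mathbb G_m$.

If $\mathbb G_a$ acted nontrivially on $D_v$, then $D_v\cap U$ would contain an open subset $\mathbb A^1\times B$.
Such a variety has no nonzero logarithmic $3$-form, whereas $D_v\cap U$ has one.

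Let $\mathbb G_m$ act. At a zero-dimensional stratum, let $a_0,\dots,a_3$ be the weights on the tangent lines of the four triple curves through it.
By adjunction, each of these curves is a $\PP^1$ containing exactly two zero-dimensional strata.
They form a graph, and we consider one of its connected components.

The sum $\sum a_i$ is the weight on the fiber of $\mathcal Ext^1(\Omega^1_{X_0},\cO)$.
As $X_0$ is the divisor of $t$ in a regular scheme, this sheaf restricts to a trivial line bundle on each triple curve.
So $\sum a_i$ is the same at all vertices of our component.
Now take two vertices where the weight on the fiber of $H$ is respectively largest and smallest.
At one of them all $a_i\ge0$, and at the other all $a_i\le0$.
Hence the sum is zero, and all $a_i$ vanish at any vertex of largest weight.
Its neighbors then have largest weight too, and so the $a_i$ vanish at all vertices.
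Every $D_v$ contains a zero-dimensional stratum, so the action is trivial.
\end{proof}

\section{Families of curves in positive characteristic}\label{sec:families}

Choose a rational $\varepsilon>0$ such that every $\beta_v-3\varepsilon H^2$ is interior to $\Mov(D_v)$.
By Proposition \ref{prop:ample} and (H3), there are smooth curves $C_{v,j}\to D_v$, possibly repeated, on which $T_{D_v}$ is ample, and such that
\begin{equation}\label{eq:class}
H^2+\sum\nolimits_j[C_{v,j}]\ \in\ \Q_{>0}\cdot(\beta_v-2\varepsilon H^2).
\end{equation}

Let $R\subset\kappa$ be a finitely generated ring over which we can define $X_0\subset\PP$, its strata, $Z$, the curves $C_{v,j}$, and line bundles forming a basis of each $N^1(D_v)_\Q$.
After localizing $R$, these objects are flat over $R$, and the properties in Section \ref{sec:embedding} and the ampleness on the $C_{v,j}$ hold on every geometric fiber.
This includes Lemma \ref{lem:fields}, which asserts the injectivity of a linear map.

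Fix a homomorphism $R\to\F=\overline{\F}_p$.
\emph{Until the end of Section \ref{sec:rigidity} we work on this fiber and keep the same notation.}
The class of a curve in $D_v$ is recorded by its degrees on the chosen line bundles.

\begin{defin}
A \emph{split family} on $D_v$ is a family of good curves in $D_v$ over a smooth irreducible variety $P$, with morphisms $z_i\colon P\to D_{e(i)}$ enumerating the points where the curves meet the double surfaces.
We require that the evaluation map from the universal curve to $D_v$, the maps $z_i$, and the maps $(z_i,z_j)$ for $i\ne j$ be smooth.
\end{defin}

We use repeatedly the following fact.
\begin{itemize}
\item[(T)] Consider a finite flat generically \'etale cover of a smooth irreducible base. Suppose that some fiber has exactly one non-reduced point, that this point has length two, and that the total space is smooth there. Then the monodromy contains the transposition of the two sheets meeting at this point.
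\end{itemize}
Indeed, over the strict henselization these two sheets form an irreducible double cover, while the others split.

\begin{lem}\label{lem:ci}
There is a split family $P'_v$ of class $H^2$ for which all $(z_i,z_j)$ with $i\ne j$, and hence all $z_i$, have geometrically irreducible generic fiber.
\end{lem}
\begin{proof}
This is the uniform position argument.
Let $P'_v$ parametrize bases of good pencils, with an ordering of the points of $F_\Pi\cap D_e$ for each $e\ni v$.
The smoothness conditions follow from (H1).

Fix at most two general points on the double surfaces, and consider the vector space of pairs in $V^2$ vanishing there.
On each $D_e$ the monodromy of the remaining points is $2$-transitive, because by (H1) the incidence variety for two further points is a vector bundle over an irreducible base.
By (H1) again, some pair cuts out one point of length two on $D_e$, away from the fixed points, and is transverse to the double surfaces of $D_v$ everywhere else.
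By (T), the monodromy is the product of the full symmetric groups.
So $P'_v$ and the fibers in question are irreducible.
\end{proof}

\begin{prop}\label{prop:family}
There is a split family $P_v$, whose class is a positive multiple of $\beta_v-2\varepsilon H^2$, for which every $z_i$ has geometrically irreducible generic fiber.
\end{prop}

Frobenius is used to produce free curves of higher genus as in \cite{JLR}.
Gluing free curves to obtain irreducible fibers is an idea of Koll\'ar \cite{Ko}.

\begin{proof}
Put $Y=D_v$.

\emph{Step 1: free maps.}
Call a finite map $f\colon C\to Y$ from a connected projective nodal curve \emph{free} if $H^1(C,f^*T_Y\otimes\mathcal I)=0$ for every ideal $\mathcal I$ of colength at most two.
This is an open condition.
Free maps form a smooth stack $\cM$, in which all nodes can be smoothed.
Evaluation at one point or at two distinct points is a smooth morphism, and so is evaluation of the $1$-jet at a smooth point.
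A dimension count then shows that the general member of any component of $\cM$ is the embedding of a good curve.

Gluing two free maps $C_1,C_2\to Y$ at smooth points with the same image gives a free map.
To see this, let $x$ be the new node.
If $\mathcal I$ is nontrivial at $x$, it contains a direct sum of ideals of colength at most two on $C_1$ and on $C_2$.
Otherwise we may assume that $\mathcal I|_{C_2}$ has colength at most one, and $\mathcal I$ is an extension of $\mathcal I|_{C_1}$ by $\mathcal I|_{C_2}(-x)$.
In both cases the vanishing follows.

If $\mathcal E$ is an ample bundle on a smooth curve of genus $g$, then all high Frobenius pullbacks of $\mathcal E$ are quotients of sums of line bundles of degree $2g+1$ \cite[Proposition 7.3]{Ha}.
So after composition with a fixed power of Frobenius, the curves $C_{v,j}$ and the general linear section $F\subset Y$ of codimension two become free.
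Deformations of free maps cover a dense open subset of $Y$.
We can therefore attach a deformation of each of the former curves to the latter.
The resulting combs are free, and their class is proportional to \eqref{eq:class}.
They form a bounded family, so some component $M'$ of $\cM$ contains such combs for a Zariski dense set of sections $F$.

Choose an irreducible variety $B$, smooth over $M'$, which parametrizes good curves and over which the points on the double surfaces are given by sections $x_i$.
Let $\cC\to B$ be the universal curve.

\emph{Step 2: the generic fiber of $\cC\to Y$ is geometrically irreducible.}
Let $Y'\to Y$ be the normalization of $Y$ in the algebraic closure of $\F(Y)$ in $\F(\cC)$.
It is separable, since $\cC\to Y$ is smooth.
The geometric generic member of $M'$ lifts to $Y'$.
Any member of $M'$ is a specialization of it over a discrete valuation ring.
The total space of such a family is normal and $Y'\to Y$ is finite, so every member lifts.
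Thus for a dense set of sections $F$, the preimage of $F$ in $Y'$ has a component purely inseparable over $F$.
For general $F$ this preimage is irreducible by Bertini's theorem, and generically \'etale over $F$.
Hence $Y'=Y$.

\emph{Step 3: doubling.}
By Step 2, $W\times_Y\cC$ is irreducible whenever $W$ is irreducible and dominates $Y$.
In particular $Q=\cC\times_Y\cC$ is irreducible.
It parametrizes pairs of curves glued at a point, so it maps to a single component of $\cM$.
Let $M$ be the open part of that component where the curves avoid the triple curves and have no component in a double surface.
Let $M_e$ be the preimage of $D_e$ in the universal curve over $M$.
It is smooth over $D_e$, and finite flat over $M$.

Over the generic point of $Q$, the sheets of $\coprod_e M_e\to M$ are the points $x_i'$ on the first curve and $x_j''$ on the second.
Suppose that $x_i$ and $x_j$ lie on the same $D_e$.
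Both dominate $D_e$, so $Q$ contains a curve whose node identifies $x_i'$ with $x_j''$.
Its fiber in $M_e$ has length two at the node.
By (T), the monodromy contains the transposition $(x_i'\,x_j'')$.
These transpositions generate the product of the full symmetric groups.
Hence each $M_e$ is irreducible, and so is the variety $P_v$ of good curves in $M$ with an ordering of their points on each $D_e$.
This is a split family of the required class.

\emph{Step 4: the fibers.}
Let $z$ be a geometric generic point of $D_e$. We first show that the smooth fiber $M_{e,z}$ is connected.
Let $W$ be a component of the locus in $B$ where $x_i$ maps to $z$.
By freeness, the curves parametrized by $W$ dominate $Y$.
So the glued curves whose first member is in $W$ form an irreducible variety $Q_W$.
Marking $x_i'$ maps $Q_W$ into one component $c'(i,W)$ of $M_{e,z}$.
Define $c''(j,W')$ in the same way using the second member.

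Glue a curve of $W$ to a curve of $W'$ at their points over $z$, and mark the node.
This gives a point of both $c'(i,W)$ and $c''(j,W')$.
So all these components coincide, and their common value is invariant under the Galois group of $\F(D_e)$.
That group permutes the components of $M_{e,z}$ transitively, because $M_e$ is irreducible.
Hence $M_{e,z}$ is connected.

Finally, repeat the monodromy argument of Step 3 over $M_{e,z}$, with $Q_W$ in place of $Q$.
Smoothness of evaluation at two points shows that the hypotheses of (T) hold, and that each $x_l$ with $l\ne i$ still dominates its double surface.
We get all transpositions $(x_l'\,x_j'')$ with $l\ne i$ and $x_l,x_j$ on the same double surface.
Each half has at least two points on every $D_e$, so these generate the stabilizer of $x_i'$.
Therefore the fibers of $P_v$ over $z$ are irreducible.
\end{proof}

\section{Matching along the double surfaces}\label{sec:matching}

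Choose dense open subsets $G_e\subset D_e$ over which all the maps $z_i$ to $D_e$, for the families on both sides, have nonempty geometrically irreducible fibers.
For $P'_v$ we also require that, for every $z\in G_{e(i)}$ and $j\ne i$, the fiber of $(z_i,z_j)$ over $(z,z')$ be geometrically irreducible for general $z'$.

Replace $P_v$ and $P'_v$ by the open subsets where every $z_i$ lies in $G_{e(i)}$.
Since $(z_i,z_j)$ is smooth, these subsets are dense in each fiber of $z_i$ over $G_{e(i)}$, and all the properties persist.

Everything is now defined over a finite field, and $\F_q$ will run through its extensions.
The constants in $O(\cdot)$ do not depend on $q$, and $o(1)$ refers to $q\to\infty$.
Let $u_e$ be the zero-cycle of degree one which gives equal weight to all points of $G_e(\F_q)$.

\begin{prop}\label{prop:matching}
For large $q$, there are positive rational weights on the curves in $P_v(\F_q)$ and $P'_v(\F_q)$ such that the resulting one-cycle has class $\beta_v-\varepsilon H^2$ and meets each $D_e$ in the zero-cycle
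\[(w_e-\varepsilon H^2\cdot D_e)\,u_e.\]
The weights in the family $P=P_v$ or $P'_v$ are $O(q^{-\dim P})$.
\end{prop}
\begin{proof}
For a function $\rho$ on $P(\F_q)$, let $\rho_i$ be the density, with respect to $u_{e(i)}$, of the pushforward by $z_i$ of $\rho$ times the uniform probability measure.

Give the curves of $P_v(\F_q)$ equal weights, with total class $\beta_v-2\varepsilon H^2$.
By the Lang--Weil estimate \cite{LW}, which is uniform in families, this cycle meets $D_e$ in
\[(w_e-2\varepsilon H^2\cdot D_e+\psi_e)\,u_e,\]
where $\psi_e$ is a function of mean zero with $\|\psi_e\|_\infty=o(1)$.

We correct this error using $P'_v$.
Let $\mathcal G$ be the space of tuples $(g_i)$ of rational-valued functions on the sets $G_{e(i)}(\F_q)$ which have a common mean $\bar g$.
To such a tuple associate the function
\[\rho=\bar g+\sum\nolimits_i(g_i\circ z_i-\bar g)\qquad\text{on }P'_v(\F_q).\]
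Then $(g_i)\mapsto(\rho_i)$ is an endomorphism of $\mathcal G$.

Put $d=\dim P'_v$. Each fiber of $z_i$ has $q^{d-2}(1+o(1))$ rational points.
For fixed $z$, the fiber of $(z_i,z_j)$ over $(z,z')$ has $q^{d-4}(1+o(1))$ rational points for all but $O(q)$ values of $z'$.
By smoothness it always has $O(q^{d-4})$.
So our endomorphism differs from the identity by $o(1)$ in the operator norm for $\|\cdot\|_\infty$.
We can therefore solve
\[\rho_i=1-\frac{\psi_{e(i)}}{\varepsilon H^2\cdot D_{e(i)}}\qquad\text{for all }i,\]
and the solution satisfies $\rho=1+o(1)$.
Give the curves of $P'_v(\F_q)$ the weights $\varepsilon\rho/|P'_v(\F_q)|$.
\end{proof}

The zero-cycle in Proposition \ref{prop:matching} is the same for the two components containing $D_e$.

\section{Rigidity over a finite field}\label{sec:rigidity}

Let $\cF$ be the set of good pencils defined over $\F_q$.
To the weighted curves of Proposition \ref{prop:matching}, for all $v$, add the curves $F_\Pi$ for $\Pi\in\cF$, each with weight $\varepsilon/|\cF|$.
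The part in $D_v$ now has class $\beta_v$.
Multiplying by a common denominator $n$, we get a finite list $\cL$ of curves with repetitions.
We call its members \emph{blocks}, and we call the copies of the $F_\Pi$ \emph{global blocks}.
The normal bundle $N_B$ of a block is taken in $X_0$ if $B$ is global, and in $D_v$ otherwise.

A \emph{slot} is a pair $(B,y)$ with $y\in(B\cap U)(\F)$.
A \emph{crossing} is a pair of slots $(B,y),(B',y)$ with $T_yB\ne T_yB'$.
A family of sections $\theta_B\in H^0(B,N_B)$ \emph{respects} this crossing if
\begin{equation}\label{eq:crossing}
\theta_B(y)=\theta_{B'}(y)\quad\text{in}\quad T_yU/(T_yB+T_yB').
\end{equation}
This is one linear condition. It says that the affine lines $\theta_B(y)+T_yB$ and $\theta_{B'}(y)+T_yB'$ meet.
The aim of this section is the following.

\begin{prop}\label{prop:rigid}
For large $q$, and after repeating the list $\cL$ sufficiently many times, there is a set of crossings, no two of which share a slot, which is respected only by the zero family.
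\end{prop}

We first treat the global curves, ignoring the restriction on slots.
The argument is an infinitesimal form of the fundamental theorem of projective geometry.
It uses two facts.
First, three pairwise meeting affine lines with linearly independent directions have a common point.
Second, a map between finite abelian groups which is additive on all but a fraction $\eta<1/6$ of pairs agrees with a homomorphism outside a fraction $2\eta$ of its domain \cite{BLR}.

\begin{lem}\label{lem:test}
Let $q$ be large. Suppose that sections $\theta_\Pi\in H^0(N_{F_\Pi})$, $\Pi\in\cF$, are defined over $\F_q$ and respect all crossings between the curves $F_\Pi$. Then they are all zero.
\end{lem}
\begin{proof}
Here $V$ denotes the space of sections over $\F_q$, and ``most'' means all but a fraction $O(1/q)$.
By \eqref{eq:koszul} we view $\theta_\Pi$ as a linear map $\Pi\to V/\Pi$.

\emph{Step 1.} Let $s\ne0$ belong to a good pencil. We claim that there is $\delta(s)\in V/\spn s$ which reduces to $\theta_\Pi(s)$ for every $\Pi\in\cF$ containing $s$.

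For a good pencil $\Pi=\spn{s,a}$, the class $\theta_\Pi(s)$ is an affine line $\ell_a\subset V/\spn s$ with direction $a$.
Suppose that $\spn{s,b}$ is also good, and that $s,a,b$ cut out a reduced finite subset of $U$.
Each point of this subset is a crossing, at which the two tangent lines span $\ker ds$.
So the difference of an element of $\ell_a$ and an element of $\ell_b$ vanishes on the subset.
On the connected reduced curve $F_\Pi$ it is then a constant multiple of $b$.
By \eqref{eq:koszul} it lies in $\spn{s,a,b}$, which means that $\ell_a$ meets $\ell_b$.

Given three lines $\ell_{a_i}$, choose $b,b'\in V$ general, which is possible for large $q$.
Then $\ell_{a_i},\ell_b,\ell_{b'}$ meet pairwise and have independent directions, so each $\ell_{a_i}$ contains the point $\ell_b\cap\ell_{b'}$.
Thus any three of the lines have a common point.
Since they are not all parallel, they all pass through a single point $\delta(s)$.

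By construction $\delta(\lambda s)=\lambda\delta(s)$ for $\lambda\in\F_q^\times$, and
\begin{equation}\label{eq:pencil}
\delta(s+s')\equiv\delta(s)+\delta(s')\pmod{\spn{s,s'}}\qquad\text{if $\spn{s,s'}$ is good.}
\end{equation}

\emph{Step 2.} We claim that there is a linear map $\Lambda\colon V\to V$ such that $\Lambda(s)$ lifts $\delta(s)$ for most $s$.

Fix $s_0\neq 0$ in a good pencil and a lift $d_0\in V$ of $\delta(s_0)$.
If $\spn{s,s_0}$ is good, then by \eqref{eq:pencil} there is a unique lift $d(s)$ of $\delta(s)$ such that $d(s)+d_0$ lifts $\delta(s+s_0)$.
For most pairs $(s,s')$, the vectors $s,s',s_0$ are independent and all the pencils used below are good.
Put $x=d(s)+d(s')$.
By \eqref{eq:pencil}, we have $\delta(s+s'+s_0)\equiv x+d_0$ modulo $\spn{s+s_0,s'}$ and modulo $\spn{s,s'+s_0}$, hence modulo $s+s'+s_0$.
It follows that $\delta(s+s')\equiv x$ modulo $\spn{s+s',s_0}$.
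The same holds modulo $\spn{s,s'}$, hence modulo $s+s'$.
So $d(s+s')=d(s)+d(s')$ for most pairs.
Therefore $d$ agrees with an additive map $\Lambda$ at most points.

For $\lambda\in\F_q$, the additive map $\Lambda_\lambda(s)=\Lambda(\lambda s)-\lambda\Lambda(s)$ satisfies $\Lambda_\lambda(s)=c_ss$ with $c_s\in\F_q$, for most $s$.
Given two such nonzero vectors $s,s'$, choose $a$ independent of each of them such that $a$, $s+a$ and $s'+a$ also have this property.
Additivity gives $c_s=c_a=c_{s'}$.
So $\Lambda_\lambda$ is multiplication by a scalar $c(\lambda)$.
The map $c$ is a derivation of $\F_q$, hence zero, and $\Lambda$ is linear.

\emph{Step 3.} Let $\xi$ be the vector field on $\PP$ defined by $\Lambda$.
Let $y\in U(\F_q)$, and let $V_y\subset V$ be the space of sections vanishing at $y$.
Among the lines $\theta_\Pi(y)+T_yF_\Pi$ with $\Pi\subset V_y$ there are three with independent directions, and any two non-parallel ones meet.
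So they have a common point $\zeta(y)\in T_yU$.

If $s$ lies in a good pencil in $V_y$ and $\Lambda(s)$ lifts $\delta(s)$, then
\[ds(\xi(y))=\Lambda(s)(y)=\delta(s)(y)=ds(\zeta(y)).\]
A section in a good pencil vanishes at $O(q^2)$ rational points.
By double counting, for most $y$ the displayed equality holds for more than half of the $s\in V_y$.
These span $V_y=T^*_y\PP$, so $\xi(y)=\zeta(y)\in T_yU$.

Thus the image of $\xi$ in $H^0(D_v,N_{D_v/\PP})$ vanishes at most rational points of $D_v$, and so it is zero for large $q$.
By Lemma \ref{lem:fields} we get $\xi=0$. Hence $\delta(s)=0$ for most $s$.
For an arbitrary $s$ in a good pencil, \eqref{eq:pencil} now gives $\delta(s)\equiv0$ modulo $\spn{s,s'}$ for most $s'$.
So $\delta(s)=0$.
\end{proof}

Lemma \ref{lem:test} uses each slot many times.
To avoid this, we produce many copies of each block which are forced to carry the same section.

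\begin{proof}[Proof of Proposition \ref{prop:rigid}]
The blocks belong to fixed families.
So there is an integer $c$, independent of $q$, such that $h^0(N_B)\le c$, and such that a section of $N_B$ which vanishes at more than $c$ points of an irreducible component vanishes on that component.
Each component has at least $q/2$ points in $U(\F_q)$.

Let $y\in U(\F_q)$.
By the smoothness of the evaluation maps and the bound on the weights, $O(nq^{-2})$ blocks pass through $y$.
At least $c'nq^{-2}$ of them are global, for a constant $c'>0$.
Only $O(nq^{-3})$ of the global ones are tangent to a given plane in $T_yU$.

\emph{Step 1: a pattern of crossings.}
Mark $2c+1$ points of $U(\F_q)$ on each irreducible component of each block.
Enlarging $n$, we arrange that all possible markings occur equally often among the copies of each curve.
Then a given point is marked on $O(nq^{-3})$ blocks.
For every $\Pi\in\cF$, set aside two copies of $F_\Pi$ with disjoint markings, and call them \emph{spare}.

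For each block $B$ we choose at most $c$ crossings $(B,y),(B',y)$ such that:
\begin{enumerate}[(a)]
\item $y$ is marked on $B$ and not on $B'$, and $B'$ is global and not spare;
\item the corresponding functionals $\theta\mapsto\theta(y)\bmod(T_yB+T_yB')$ form a basis of $H^0(N_B)^*$;
\item no slot is used twice, as $B$ runs through $\cL$.
\end{enumerate}
This is done one crossing at a time.
Suppose that $\theta\ne0$ is a rational section of $N_B$ killed by the functionals chosen so far.
There is an unused marked point $y$ of $B$ with $\theta(y)\ne0$.
We need a block $B'$ through $y$, as in (a) and (c), which is not tangent to the plane spanned by $T_yB$ and $\theta(y)$.
At least $c'nq^{-2}/2$ non-spare global blocks pass through $y$, and the other requirements exclude $O(nq^{-3})$ of them.
So $B'$ exists for large $q$.

Let $W=\bigoplus_{B\in\cL}H^0(N_B)$.
By (b), for $\theta\in W$ there is a unique $\Phi\theta\in W$ such that $(\Phi\theta)_B$ and $\theta_{B'}$ satisfy \eqref{eq:crossing} at all the chosen crossings.
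The linear map $\Phi$ is defined over a finite field, so $\Phi^h=\Phi^{2h}$ for some $h\ge2$.

\emph{Step 2: free crossings.}
Call a slot \emph{free} if it was not used in Step 1, and call a crossing free if both its slots are free.
We claim that a family $\theta\in W$ respecting all free crossings is zero.
The set of free crossings is Galois stable, so we may assume that $\theta$ is defined over $\F_q$.

At any point of $F_\Pi\cap U$, at least one of the two spare copies has a free slot.
Let $y$ be a rational point which is marked on neither of them.
Comparing both with spare copies of other curves through $y$, we see that their sections agree at $y$ modulo two different planes containing $T_yF_\Pi$.
So they agree at $y$.
Hence the two spare copies carry the same section $\theta_\Pi$.
These sections respect all crossings, and they vanish by Lemma \ref{lem:test}.

Any block $B$ has at least $c+1$ marked points with free slots on each component.
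The same comparison shows that $\theta_B$ vanishes at these points, and so $\theta_B=0$.

\emph{Step 3: repetition.}
There are finitely many free crossings, say $r$.
Take copies $\cL_j$ of $\cL$ indexed by $j\in\Z/hr$.
For each crossing $(B,y),(B',y)$ of Step 1 and each $j$, take the crossing between $B$ in $\cL_{j+1}$ and $B'$ in $\cL_j$.
For $l=1,\dots,r$, take also the $l$-th free crossing inside $\cL_{hl}$.
No slot is used twice.

Suppose that $(\theta^j)_j$ respects these crossings.
Then $\theta^{j+1}=\Phi\theta^j$, so $\theta^0=\Phi^{hr}\theta^0=\Phi^h\theta^0$, and $\theta^{hl}=\theta^0$ for all $l$.
Thus $\theta^0$ respects every free crossing.
By Step 2 it is zero, and so are all the $\theta^j$.
\end{proof}

\section{From finite fields to the generic fiber}\label{sec:lifting}

Consider unramified maps $C\to X_0$ from projective nodal curves with the following property: the curve avoids the triple curves, and every point over a double surface is a node whose two branches lie in the two adjacent components and are transverse to that surface.
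Call such a map \emph{transverse}.
It is \'etale locally a regular immersion, so it has a normal bundle $N_C$ of rank two.
Since $\omega_{X_0}$ is trivial, we have $\wedge^2N_C\simeq\omega_C$.
Serre duality gives
\begin{equation}\label{eq:duality}
H^1(C,N_C)\simeq H^0(C,N_C)^*.
\end{equation}

\begin{lem}\label{lem:nodes}
Let $C\to X_0$ be transverse.
Let $(a_l,b_l)$ be disjoint pairs of smooth points such that $a_l$ and $b_l$ have the same image in $U$ and different tangent lines.
Suppose that the functionals $\lambda_l$ given by \eqref{eq:crossing} form a basis of $H^0(C,N_C)^*$.
Let $C'$ be obtained by identifying each $a_l$ with $b_l$. Then $H^0(C',N_{C'})=0$.
\end{lem}
\begin{proof}
At the $l$-th new node choose coordinates in which $C'=\{xy=z=0\}$, with $a_l$ on the $x$-axis.
Then $\lambda_l(\theta)=dz(\theta(a_l))-dz(\theta(b_l))$.
A section $\nu$ of $N_{C'}$ is locally given by $xy\mapsto\varphi_l$ and $z\mapsto\psi_l$, with $\varphi_l,\psi_l\in\cO_{C'}$.
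It induces a rational section of $N_C$, equal to
\[\frac{\varphi_l}{x}\,\partial_y+\psi_l\,\partial_z\ \text{ near }a_l,\qquad\frac{\varphi_l}{y}\,\partial_x+\psi_l\,\partial_z\ \text{ near }b_l,\]
and regular away from these points.

Write the volume form as $f_l\,dx\wedge dy\wedge dz$, and let $\theta\in H^0(C,N_C)$.
The residue theorem for the rational section $\nu\wedge\theta$ of $\omega_C$ gives
\[\sum\nolimits_l f_l(0)\,\varphi_l(0)\,\lambda_l(\theta)=0.\]
The $\lambda_l$ are independent, so all $\varphi_l(0)$ vanish and $\nu\in H^0(C,N_C)$.
Moreover $\lambda_l(\nu)=\psi_l(0)-\psi_l(0)=0$ for all $l$.
The $\lambda_l$ span the dual space, so $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the blocks of Proposition \ref{prop:rigid}.
By Proposition \ref{prop:matching}, each point of a double surface lies on equally many non-global blocks from either side.
Glue these in pairs in any way, and take the disjoint union with the global blocks.
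We get a transverse map $C\to X_0$ over $\F$ whose part in $D_v$ has class $m\beta_v$, for an integer $m$ independent of $v$.

The space $H^0(C,N_C)$ embeds in $\bigoplus_BH^0(N_B)$.
So the functionals of the crossings in Proposition \ref{prop:rigid} span its dual.
Extract a basis, and glue at the corresponding crossings.
By Lemma \ref{lem:nodes} and \eqref{eq:duality}, the resulting transverse map satisfies $H^0(N_{C'})=H^1(N_{C'})=0$.

For an unramified local complete intersection morphism, the obstructions to extending it along a flat infinitesimal deformation of the target lie in $H^1$ of the normal bundle.
So the stack of maps from nodal curves to the model of $X_0$ over $R$ is smooth over $R$ at $C'$.
Transversality, the vanishing of the cohomology of the normal bundle, and having no component in $Z$ are open conditions.
The classes of the parts in the $D_v$ are locally constant.
An open neighborhood of $C'$ dominates $\Spec R$, so there is a map $C_0\to X_0$ over $\kappa$ with all these properties.

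By the same vanishing and Grothendieck's existence theorem, $C_0\to X_0$ extends to an unramified map $\cC\to\fX$, with $\cC$ a flat projective family of nodal curves over $k^\circ$.
By semicontinuity, the normal bundle of its generic fiber has no nonzero section.

It remains to compute the tropicalization.
Points reducing to $U$ retract to vertices of $S_\fX$.
Near a point of $C_0$ over $D_e$, the scheme $\fX$ is \'etale over $\Spec k^\circ[x,y,z_1,z_2]/(xy-t)$, and $\cC$ is \'etale over $\Spec k^\circ[x,y]/(xy-t)$.
The points reducing to this node form the annulus $0<\val x<1$, which retracts onto the interior of $e$ with weight one.
There are $m\beta_v\cdot D_e=mw_e$ such nodes.
So the generic fiber of $\cC$ has tropicalization $m\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) Pass to a model on which $\Gamma$ lies in the $1$-skeleton and is positively balanced.
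Let $\Gamma'$ have the weights $H^2\cdot D_e$.
Its sum of weights at $v$ is $\alpha_v(H^2)$, and $H^2$ is positive on every nonzero pseudo-effective class.
So $\Gamma+\eta\Gamma'$ is strictly positively balanced, and Theorem \ref{thm:main} applies.

(2) Let $C\trop=m\Gamma$. Choose a semi-stable model of the normalization of $C$ mapping to $\fX$.
The $i$-th coordinate of the retraction is the valuation of a local equation of $D_i$.
By the slope formula (see for example \cite{GRW}), the sum of its outgoing slopes at a component of the special fiber equals the degree of $\cO(D_i)$ on that component.
Summing over the components which retract to $v$, we get $m\sigma_v=\alpha_v(C_v)$, where $C_v$ is the sum of the components of the reduction which meet $D_v\cap U$.

Let $\sum a_iL_i$ be pseudo-effective on $D_v$, and let $\eta>0$.
Then $\sum a_iL_i+\eta H$ is numerically equivalent to an effective $\R$-divisor.
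Take its support as $Z$, and take $C$ as in the hypothesis, measuring degrees with $H$.
Then
\[0\le\Big(\sum a_iL_i+\eta H\Big)\cdot C_v\le m\,(a\cdot\sigma_v+\eta c).\]
Letting $\eta\to0$ gives $a\cdot\sigma_v\ge0$.
\end{proof}

\end{document}
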